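\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,esint}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\NN}{\mathcal N}
\newcommand{\sol}{\mathcal{WS}}
\newcommand{\MM}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[A sharp capacitary estimate and the singular set]{Stable Semilinear Elliptic Equations:\\ a Sharp Capacitary Estimate and\\ Universal Bounds for the Singular Set}
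\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stable solutions of $-\Delta u=f(u)$ in dimension $n\ge3$, where $f$ is any nonnegative, nondecreasing, convex function.

Our first result states that the set where $u=+\infty$ has Hausdorff dimension at most
\[
n-6-\frac{8}{\sqrt{n-1}-1}.
\]
This number is negative for $n\le9$ and equals the optimal value $0$ for $n=10$. Figalli and Franceschini had obtained $n-2$ in this generality, and $n-6$ under further assumptions on $f$. We also improve their bound $n-4$ for MEMS-type nonlinearities.

Our second result, which implies the first, states that the capacity of $\{f(u)>a\}$ decays locally at least like $a^{-p_n}$, where $p_n=2+4/(\sqrt{n-1}-1)$. This exponent is optimal in every dimension. It yields the optimal weak Lebesgue estimate for $D^2u$, without any symmetry assumption.
\end{abstract}

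\maketitle

\section{Introduction}

Stable solutions of
\[
-\Delta u=f(u)
\]
with $f$ finite, nonnegative, nondecreasing, and convex are locally bounded up to dimension nine \cite{CFRS}. From dimension ten on they can be singular. This paper estimates the size of the singular set with no further assumption on $f$. Throughout, $n\ge3$ and
\begin{equation}\label{eq:exponents}
p_n:=2\,\frac{\sqrt{n-1}+1}{\sqrt{n-1}-1},\qquad
\gamma_n:=\frac{n-2}{p_n}=\frac n2-\sqrt{n-1}.
\end{equation}

\subsection{Motivation: the singular set of the extremal solution}

The main example is the extremal solution of the Gelfand problem $-\Delta u=\lambda f(u)$ with zero boundary data. It belongs to the class $\sol(\Omega)$ of local weak stable solutions recalled in Section~\ref{sec:class}. In this class $f$ may blow up at a level $T_f\le+\infty$, and the singular set is $\Sigma(u)=\{u=T_f\}$.

Figalli and Franceschini \cite[Theorem 2.18]{FF} proved that
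\begin{equation}\label{eq:FF}
\dim_\HH\Sigma(u)\le n-2q_f,\qquad
q_f:=1+2\liminf_{t\uparrow T_f}\frac{\log f(t)+\int^t\sqrt{f''/f}}{\log f'(t)},
\end{equation}
when $f$ is eventually $C^2$ and satisfies certain asymptotic conditions. For an arbitrary $f$ with $T_f=+\infty$ their bound is $n-2$. If the hypotheses of \eqref{eq:FF} hold and $\log f/\log f'$ has a limit, they obtain $n-6$ when $T_f=+\infty$, and $n-4$ for nonintegrable MEMS-type nonlinearities \cite[Corollaries 2.14 and 2.19]{FF}. These two bounds do not detect the critical dimension. In $\R^{10}$, for instance, the first allows a four-dimensional singular set, although there are no singularities in $\R^9$.

\subsection{First main result: a universal bound on the singular set}

We remove the additional hypotheses and lower both bounds in every dimension. As usual, a negative bound means that the set is empty.

\begin{theorem}\label{thm:dim}
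Let $\Omega\subset\R^n$ be open and $(u,f)\in\sol(\Omega)$.
\begin{itemize}
\item[(i)] If $T_f=+\infty$, then
\[
\dim_\HH\Sigma(u)\le n-2-2p_n=n-6-\frac{8}{\sqrt{n-1}-1}.
\]
\item[(ii)] If $T_f<+\infty$ and $\int_{T_f-1}^{T_f}f=+\infty$, then
\[
\dim_\HH\Sigma(u)\le n-2-p_n=n-4-\frac{4}{\sqrt{n-1}-1}.
\]
\end{itemize}
\end{theorem}

The bound in (i) is negative exactly for $n\le9$, and the one in (ii) exactly for $n\le6$. Both ranges are optimal \cite{CFRS,BC}. For $n=10,11,12$, part (i) gives $0$, $1.30\ldots$, $2.54\ldots$ in place of $4$, $5$, $6$.

\begin{remark}\label{rmk:open}
The function $-2\log|x'|$, with $x'\in\R^{10}$, shows that no bound in (i) can be smaller than $n-10$. Thus (i) is optimal for $n=10$, and within one of optimal for $11\le n\le14$. We neither prove nor disprove the bound $n-10$ for general $f$ when $n\ge11$.
\end{remark}

\subsection{Second main result: a sharp capacitary estimate}

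Theorem~\ref{thm:dim} follows from an a priori estimate in terms of the Newtonian capacity.

\begin{theorem}\label{thm:cap}
Let $(u,f)\in\sol(B_1)$. Then, for every $a>0$,
\begin{equation}\label{eq:cap}
\capa\big(\{f(u)>a\}\cap B_{1/2}\big)\le C(n)\bigg(\frac{\|u\|_{L^1(B_1)}}{a}\bigg)^{p_n}.
\end{equation}
In no dimension $n\ge3$ can $p_n$ be replaced by a larger exponent.
\end{theorem}

The proof of \eqref{eq:FF} tests stability with functions of $u$, and the resulting exponent does not depend on $n$. We test stability instead with a maximal function $m$ of $f(u)$, whose superlevel sets are the positivity sets of a family of obstacle problems. Up to lower order terms, we prove that
\begin{equation}\label{eq:idea}
\Delta m+f'(u)\,m\ \ge\ \frac{2}{n-2}\int_0^\infty\nu_{\{m>a\}}\,da,
\end{equation}
where $\nu_D$ is the equilibrium measure of the set $D$. We then multiply $m$ by a suitable power of a Newtonian potential. The constant in \eqref{eq:idea} is the one attained by radial solutions, and it leads exactly to the exponent $p_n$.

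The next section gives the precise setting and further consequences.

\section{Statement of the results}

\subsection{Local weak stable solutions}\label{sec:class}

We adopt the framework of \cite{CFRS,FF}. Let $\NN$ be the set of lower semicontinuous, nondecreasing, convex functions $f\colon\R\to[0,+\infty]$ with $f\not\equiv+\infty$. We write $f'$ for the left derivative, equal to $+\infty$ where $f$ is. We set
\[
T_f:=\inf\{t:f'(t)=+\infty\},\qquad f(T_f):=\lim_{t\uparrow T_f}f(t).
\]
We say that $(u,f)\in\sol(\Omega)$ if $f\in\NN$, $u\in H^1_\loc(\Omega)$, $f(u),f'(u)\in L^1_\loc(\Omega)$, and
\[
\int\nabla u\cdot\nabla\xi=\int f(u)\,\xi,\qquad
\int f'(u)\,\xi^2\le\int|\nabla\xi|^2\qquad\forall\,\xi\in C^1_c(\Omega).
\]
By Fatou's lemma, the inequality extends to compactly supported $\xi\in H^1(\Omega)$. We identify $u$ with its superharmonic representative, which takes values in $(-\infty,T_f]$. The sets $\{f(u)>a\}$ are then open, and we define $\Sigma(u):=\{u=T_f\}$.

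\subsection{A bound depending on the growth of \texorpdfstring{$f$}{f}}

Theorem~\ref{thm:cap} also gives a bound of the same form as \eqref{eq:FF}.

\begin{theorem}\label{thm:Qf}
Let $(u,f)\in\sol(\Omega)$, and assume that $f(t),f'(t)\to+\infty$ as $t\uparrow T_f$. Then
\[
\dim_\HH\Sigma(u)\le n-2Q_f,\qquad
Q_f:=1+p_n\limsup_{t\uparrow T_f}\frac{\log f(t)}{\log f'(t)}.
\]
\end{theorem}

Compared with \eqref{eq:FF}, the coefficient $2$ becomes $p_n>2$, the lower limit becomes an upper limit, and no smoothness is needed. On the other hand, $Q_f$ contains no term in $f''$, so either exponent can be the larger one; see Example~\ref{ex:steps}.

\subsection{Higher integrability}

\begin{corollary}\label{cor:int}
Let $(u,f)\in\sol(B_1)$ and $q:=n/\gamma_n=\frac{2n}{n-2\sqrt{n-1}}$. Then
\[
\|D^2u\|_{L^{q,\infty}(B_{1/2})}\le C(n)\|u\|_{L^1(B_1)},
\]
and, for $0<p<p_n$,
\[
\int_{B_{1/2}}f'(u)f(u)^p\le C(n,p)\|u\|_{L^1(B_1)}^p.
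\]
\end{corollary}

For comparison, the universal estimate in \cite[Proposition 5.1]{FF} has $p=1$ and the $L^\infty$ norm on the right.

\subsection{Model cases}

\begin{example}\label{ex:radial}
Let $\gamma=\gamma_n$ and
\[
u=\frac{|x|^{2-\gamma}}{(n-\gamma)(\gamma-2)}\quad(n\ne10),\qquad u=-\frac18\log|x|\quad(n=10).
\]
Then $u\in H^1(B_1)$ and $-\Delta u=|x|^{-\gamma}=f(u)$. Here $f\in\NN$ is a multiple of $(-t)_+^{-\gamma/(2-\gamma)}$, $e^{16t}$, or $t_+^{\gamma/(\gamma-2)}$, according as $n\le9$, $n=10$, or $n\ge11$. Moreover,
\[
f'(u)=\frac{\gamma(n-\gamma)}{|x|^2}=\frac{(n-2)^2}{4|x|^2},
\]
so $u$ is stable by Hardy's inequality. The set $\{f(u)>a\}$ is a ball of capacity $c\,a^{-p_n}$, which proves the last assertion of Theorem~\ref{thm:cap}. Also $D^2u\notin L^q$ and $f'(u)f(u)^{p_n}\notin L^1$ near the origin, so Corollary~\ref{cor:int} is sharp.
\end{example}

\begin{example}\label{ex:steps}
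Let $f\in\NN$ be smooth, with $f'=e^k$ on $[k,k+1-4^{-k}]$ for all integers $k\ge1$. Both $f$ and $f'$ are comparable to $e^t$ for large $t$, so \cite[Theorem 2.18]{FF} applies. By Cauchy--Schwarz, $\int_k^{k+1}\sqrt{f''/f}\le C2^{-k}$. Hence $q_f=3$, whereas $Q_f=1+p_n>3$. For this $f$ the value $n-2q_f$ is attained in no dimension. In particular, the optimality conjectured in \cite{FF} cannot hold for each $f$ separately.

For $f(t)=e^t$, instead, $q_f=5$, and \eqref{eq:FF} remains the better bound when $n\ge11$.
\end{example}

\subsection{Comparison with the existing literature}

The closest work is \cite{FF}. From it we use only one regularity criterion, and only in the proof of Theorem~\ref{thm:Qf}.

\begin{itemize}
\item For $f(t)=e^t$, the bound $n-10$ is due to Wang \cite{Wang}. Peng and Zou \cite{PZ} extend the results of \cite{FF} to the fractional Laplacian, with sharp bounds for asymptotically exponential and power nonlinearities.
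\item For radial solutions, the exponent $q$ of Corollary~\ref{cor:int} was found by Cabr\'e and Capella \cite{CC}, and sharp pointwise bounds are due to Villegas \cite{Vil}. In the radial case our test function essentially reduces to theirs.
\item Without symmetry, sharp Morrey estimates were obtained in \cite{CFRS,PZZ,HZZ}, and these do not require convexity. If $f$ is merely nonnegative, no $L^p$ estimate for $D^2u$ with $p>1$ is possible \cite{HZZ}.
\item In the setting of Theorem~\ref{thm:dim}(ii), regularity for $n\le6$ was proved by Bruera and Cabr\'e \cite{BC} under a Crandall--Rabinowitz condition, and by Peng and Villegas \cite{PV} for radial solutions.
\item Several ideas in the proof come from elsewhere. Testing stability with $f(u)$ for general convex $f$ goes back to Nedev \cite{Ned}. Our maximal function is a form of the Gittins index \cite{Git} for Brownian motion, and its superlevel sets are those of partial balayage \cite{GS}. Inequality \eqref{eq:idea} plays the role of Simons' inequality in \cite{SSY}; Brendle \cite{Bre} uses a nonlocal quantity in a similar way. We also use Weinberger's $P$-function \cite{Wei}, the two-point maximum principle (see \cite{And}), and Maz'ya's capacitary inequality \cite{Maz}.
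\end{itemize}

\section{A maximal function built from the obstacle problem}

Neither the equation nor stability is used in this section.

\subsection{Notation}

Let $\Gamma>0$ be the fundamental solution of $-\Delta$, and let $D\subset\R^n$ be open and bounded. For bounded $\varphi$, we denote by $G_D\varphi\in H^1_0(D)$ the solution of $-\Delta z=\varphi$. The torsion function is $\tau_D:=G_D1$, and $|G_D\varphi|\le\|\varphi\|_\infty\tau_D$.

The function $\tau_D$ tends to zero at all points of $\partial D$ outside a polar set. Polar subsets of the boundary can be ignored in the maximum principle for subharmonic functions that are bounded above \cite{AG}. Boundary values will be understood in this sense.

The capacitary potential $U_D$ minimizes $\int|\nabla U|^2$ among the functions $U\in\dot H^1(\R^n)$ with $U\ge1$ in $D$, and $\capa(D)$ is the minimum. The function $U_D$ is superharmonic, takes values in $(0,1]$, and increases with $D$. The equilibrium measure $\nu_D:=-\Delta U_D$ is supported on $\partial D$ and has mass $\capa(D)$.

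\subsection{Two inequalities for the torsion function}

\begin{lemma}\label{lem:P}
Let $P:=|\nabla\tau_D|^2+\frac2n\tau_D$. Then $\sqrt P$ is subharmonic in $D$.
\end{lemma}

\begin{proof}
With $E:=D^2\tau_D+\frac1nI$ we have $\nabla P=2E\nabla\tau_D$ and $\Delta P=2|E|^2$. Hence $|\nabla P|^2\le2P\Delta P$, which is the claim.
\end{proof}

The next inequality links the interior of $D$ to its exterior. For a ball, equality holds at pairs of inverse points.

\begin{lemma}\label{lem:twopoint}
For all $x\in\R^n$ and $y\in D$,
\[
U_D(x)\ge\Big(1+\frac{|x-y|^2}{2n\,\tau_D(y)}\Big)^{-\frac{n-2}2}.
\]
In particular,
\begin{equation}\label{eq:twopoint}
1-U_D(x)\le\frac{n-2}{4n}\,\frac{|x-y|^2}{\tau_D(y)}.
\end{equation}
\end{lemma}

\begin{proof}
By exhaustion we may assume that $D$ is smooth. Set $S:=2n\tau_D$ and fix $k>\frac{n-2}2$. It suffices to show that
\[
\Psi(x,y):=\big(1+|x-y|^2/S(y)\big)^{-k}-U_D(x)\le0.
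\]
Suppose that $\sup\Psi>0$. Along a maximizing sequence, $x$ stays in a compact subset of $\R^n\setminus\overline D$, and therefore $y$ stays in a compact subset of $D$. So the supremum is attained at some $(\bar x,\bar y)$. With $z:=\bar x-\bar y$, criticality in $y$ gives $\nabla S=-2Sz/|z|^2$ at $\bar y$.

Let $R$ be the reflection across $z^\perp$, and set
\[
c:=\frac{|z|^2}{S(\bar y)},\qquad t:=\frac1{1+c},\qquad
F(\xi):=\frac{|z+(I-tR)\xi|^2}{S(\bar y+tR\xi)}.
\]
At $\xi=0$ we have $F=c$ and $\nabla F=2z/S$. Hence $S|\nabla F|^2=4c$ and $\nabla F\cdot R\nabla S=4$. Multiplying $F$ by its denominator and taking the Laplacian at $0$, we find
\[
S\Delta F+8t-2nct^2=2|I-tR|^2=2n-4(n-2)t+2nt^2.
\]
Therefore
\[
S\Delta F=2n\big(1-2t+(1+c)t^2\big)=\frac{2nc}{1+c}.
\]
The function $(1+F(\xi))^{-k}-U_D(\bar x+\xi)$ has a maximum at $0$, and $U_D$ is harmonic near $\bar x$. Thus $(k+1)|\nabla F|^2\le(1+c)\Delta F$ at $0$. This reads $4(k+1)\le2n$, contrary to the choice of $k$.
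\end{proof}

\subsection{Definition and first properties}

Fix $0\le g\in C_c^\infty(\R^n)$, and define
\[
m(x)=\MM g(x):=\sup_{D\ni x}\frac{G_Dg(x)}{\tau_D(x)},\qquad D_a:=\{m>a\}\quad(a>0),
\]
where the supremum runs over bounded open sets. Note that $\MM$ is monotone in $g$.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{itemize}
\item[(a)] The function $m$ is bounded, Lipschitz, and semiconvex. Moreover $m\ge g$, with strict inequality where $\nabla g\ne0$.
\item[(b)] There is a compactly supported $w_a\ge0$, belonging to $W^{2,s}(\R^n)$ for all $s<\infty$, such that
\[
\{w_a>0\}=D_a,\qquad-\Delta w_a=(g-a)\chi_{D_a}\ge g-a.
\]
One has $w_a\ge G_D(g-a)$ in every $D$, with equality for $D=D_a$. For each $x$, the map $a\mapsto w_a(x)$ is convex.
\item[(c)] $|D_a|\le\|g\|_{L^1}/a$, and $m(x)\le C(n)\|g\|_{L^1}$ whenever $\dist(x,\supp g)\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
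(a) For $D\ni0$, the functional $\varphi\mapsto G_D\varphi(0)/\tau_D(0)$ is given by a probability measure $\pi_D$, and
\[
m(x)=\sup_{D\ni0}\int g(x+y)\,d\pi_D(y).
\]
So $m$ is the supremum of a family bounded in $C^2$. Shrinking $D$ gives $m\ge g$.

Since $G_{B_1}(x_i)=\frac n{n+2}x_i\tau_{B_1}$, the barycenter of $\pi_D$ is nonzero when $D$ is a ball not centered at $0$. Rotating and scaling such a ball, we get $m\ge g+cr|\nabla g|-Cr^2$ for all $r>0$. This gives the strict inequality.

(b) For $L$ large, let $w_a$ minimize $\int\frac12|\nabla w|^2+(a-g)w$ among nonnegative $w\in H^1_0(B_L)$. By the basic theory of the obstacle problem \cite{KS,Caf}, $w_a\in W^{2,s}$ and $-\Delta w_a=(g-a)\chi_{\{w_a>0\}}\ge g-a$. We also have the nondegeneracy estimate
\begin{equation}\label{eq:nondeg}
\sup_{B_r(x)}w_a\ge\frac{cr^2}{2n}\qquad\text{if }x\in\overline{\{w_a>0\}}\text{ and }a-g\ge c>0\text{ in }B_r(x)\subset B_L.
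\end{equation}
Since $w_a\le\Gamma*g$, which tends to zero at infinity, \eqref{eq:nondeg} forces $w_a=0$ on a large sphere inside $B_L$. Outside that sphere $w_a$ is subharmonic, so it vanishes there too. We extend it by zero.

The maximum principle gives $w_a\ge G_D(g-a)$ in $D$, with equality for $D=\{w_a>0\}$. Hence $w_a(x)=\sup_{D\ni x}\big(G_D(g-a)(x)\big)_+$. This shows that $\{w_a>0\}=D_a$ and that $w_a$ is convex in $a$.

(c) The first bound follows from $0=\int\Delta w_a=\int_{D_a}(a-g)$. If $x\in D_a$ and $\dist(x,\supp g)\ge1$, then \eqref{eq:nondeg} gives $a/(8n)\le\sup_{B_{1/2}(x)}\Gamma*g\le C\|g\|_{L^1}$.
\end{proof}

\subsection{The differential inequality}

By Alexandrov's theorem, $m$ has a second order Taylor expansion at almost every point. We write $\Delta m$ for the trace of the corresponding Hessian. Let $\nu_a:=\nu_{D_a}$, and let $\sigma_a$ be the restriction of $\HH^{n-1}$ to $\{m=a\}$.

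\begin{proposition}\label{prop:key}
For a.e.\ $a>0$ one has $\nu_a=\rho_a\sigma_a$ for some density $\rho_a$, and the following holds at $\sigma_a$-a.e.\ point $x_0$. If $A\in\R$ satisfies
\begin{equation}\label{eq:hypA}
G_{D_a}(\Delta g)(x)\ge-A\,\tau_{D_a}(x)-o(|x-x_0|)\qquad\text{as }D_a\ni x\to x_0,
\end{equation}
then
\begin{equation}\label{eq:key}
\Delta m(x_0)+A\ge\max\bigg\{\frac{2|\nabla m(x_0)|^2}{na},\ \frac{2}{n-2}|\nabla m(x_0)|\,\rho_a(x_0)\bigg\}.
\end{equation}
\end{proposition}

\begin{proof}
By Sard's theorem, the coarea formula, and Lemma~\ref{lem:basic}, almost every $a>0$ has the following properties:
\begin{itemize}
\item $a$ is a regular value of $g$;
\item $\sigma_a$ is finite, and at $\sigma_a$-a.e.\ point $m$ has a second order expansion with nonzero gradient;
\item for each $x\in\mathbb Q^n$, the convex function $s\mapsto w_s(x)$ has a second order expansion at $s=a$.
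\end{itemize}
Fix such a level and write $D=D_a$, $w=w_a$, $\tau=\tau_D$. Constants in this proof may depend on $g$ and $a$, and from Step 3 on also on $x_0$.

\step{Step 1: Absolute continuity.}
By Lemma~\ref{lem:basic}(a), $g<a$ on $\partial D$, so $a-g\ge c>0$ near $\partial D$. Let $x\in\partial D$ and let $r$ be small. By \eqref{eq:nondeg} there is $y\in D\cap B_r(x)$ with $|\nabla w(y)|\ge cr$.

The field $\nabla w$ is continuous, vanishes on $\partial D$, and solves $-\Delta\nabla w=\nabla g$ in $D$. Hence $|\nabla w|\le C\tau$, and so $\tau(y)\ge cr$. Now \eqref{eq:twopoint} gives $0\le1-U_D\le Cr$ in $B_{2r}(x)$. Testing $\Delta(1-U_D)=\nu_a$ with a cutoff, we obtain $\nu_a(B_r(x))\le Cr^{n-1}$. Therefore $\nu_a=\rho_a\sigma_a$, and at $\sigma_a$-a.e.\ $x_0$,
\begin{equation}\label{eq:density}
\rho_a(x_0)=\lim_{r\downarrow0}\frac{\nu_a(B_r(x_0))}{\sigma_a(B_r(x_0))}.
\end{equation}

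\step{Step 2: Second differences.}
The function $w_{a+\delta}-w+\delta\tau$ is nonnegative in $D$, by Lemma~\ref{lem:basic}(b), and harmonic in $D\cap D_{a+\delta}$. At rational points of $D$ it has a second order expansion in $\delta$, whose linear term must vanish. Harnack's inequality then gives a harmonic function $J\ge0$ in $D$ such that
\begin{equation}\label{eq:expansion}
w_{a+\delta}=w-\delta\tau+\tfrac12\delta^2J+o(\delta^2)\qquad\text{locally uniformly in }D.
\end{equation}
We also set $h:=a-g-G_D(\Delta g)$. This function is harmonic in $D$ with boundary values $a-g$, so $0\le h\le a$.

Let $b\in\R^n$, and consider levels $a_i^\pm=a\pm\eps b_i+\frac12\eps^2c_i+o(\eps^2)$ for $i=1,\dots,n$. Define
\[
Z_\eps:=\frac1{\eps^2}\sum_{i,\pm}\Big[w_{a_i^\pm}(\,\cdot\pm\eps e_i)-G_D\big(g(\,\cdot\pm\eps e_i)-a_i^\pm\big)\Big].
\]
Each bracket is superharmonic in $D$ with nonnegative boundary values. So $Z_\eps$ is superharmonic and nonnegative. Since $g$ is smooth,
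\begin{equation}\label{eq:Gsum}
\sum_{i,\pm}G_D\big(g(\,\cdot\pm\eps e_i)-a_i^\pm\big)
=2nw+\eps^2G_D(\Delta g)-\eps^2\Big(\sum_ic_i+o_\eps(1)\Big)\tau,
\end{equation}
with $o_\eps(1)$ uniform in $D$. By \eqref{eq:expansion}, at each point of $D$,
\[
\sum_{i,\pm}w_{a_i^\pm}(\,\cdot\pm\eps e_i)
=2nw+\eps^2\Big(\Delta w-2b\cdot\nabla\tau+|b|^2J-\tau\sum_ic_i\Big)+o(\eps^2).
\]
As $\Delta w=a-g$ in $D$, we conclude that
\begin{equation}\label{eq:Hb}
Z_\eps\to H_b:=h-2b\cdot\nabla\tau+|b|^2J\ge0\qquad\text{in }D.
\end{equation}

Since $b$ is arbitrary, $2t|\nabla\tau|\le h+t^2J$ for all $t>0$. With $P$ as in Lemma~\ref{lem:P}, the function $2t\sqrt P-h-t^2J$ is subharmonic and at most $2t\sqrt{2\tau/n}$. By the maximum principle it is nonpositive. Taking $t=|b|$, we improve \eqref{eq:Hb} to
\begin{equation}\label{eq:Hgain}
H_b\ge2|b|\Big(\sqrt{|\nabla\tau|^2+\tfrac2n\tau}-|\nabla\tau|\Big).
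\end{equation}

\step{Step 3: Passing to the boundary.}
Let $x_0\in\{m=a\}$ be a point where \eqref{eq:density} holds and $m$ has a second order expansion with $b:=\nabla m(x_0)\ne0$. Translate so that $x_0=0$, and set $e:=b/|b|$ and $K:=\Delta m(0)+A$. For small $r_0$,
\begin{equation}\label{eq:balls}
m>a\ \text{ on }\overline{B_{r_0}(r_0e)}\setminus\{0\},\qquad m<a\ \text{ in }B_{r_0}(-r_0e).
\end{equation}
Comparison gives $\tau\ge\tau_{B_{r_0}(r_0e)}$ in the first ball, and $\tau\le C\dist(\cdot,B_{r_0}(-r_0e))$ in $D$. A harmonic function on $\{x\cdot e>0\}$ lying between $0$ and $C\,x\cdot e$ is linear. Hence there are $r_j\downarrow0$ and $\beta\in(0,\infty)$ such that
\begin{equation}\label{eq:blowup}
\tau(r_jx)/r_j\to\beta\,x\cdot e\qquad\text{in }C^1_\loc(\{x\cdot e>0\}).
\end{equation}

In Step 2 choose $a_i^\pm:=m(\pm\eps e_i)$, so that $\sum_ic_i=\Delta m(0)$. The functions $w$ and $w_{a_i^\pm}(\cdot\pm\eps e_i)$ are nonnegative, of class $C^1$, and zero at the origin. They are therefore $o(|x|)$. By \eqref{eq:Gsum} and \eqref{eq:hypA},
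\[
\limsup_{j\to\infty}Z_\eps(r_je)/r_j\le(K+o_\eps(1))\beta.
\]
On the other hand, for $r\le r_0$ the function $Z_\eps$ dominates its Poisson integral in $B_r(re)$. The Poisson kernel at $(te,y)$, divided by $t$, tends to $2|\mathbb S^{n-1}|^{-1}|y|^{-n}$ as $t\downarrow0$. We apply Fatou's lemma, first as $t=r_j\to0$ and then as $\eps\to0$. After rescaling, this gives
\begin{equation}\label{eq:poisson}
K\beta\ge\frac2{|\mathbb S^{n-1}|}\int_{\partial B_1(e)}\frac{H_b(ry)}{r}\,\frac{d\HH^{n-1}(y)}{|y|^n}\qquad\forall\,r\le r_0.
\end{equation}
By \eqref{eq:Hgain} and \eqref{eq:blowup}, for $y\in\partial B_1(e)\setminus\{0\}$,
\[
\liminf_{j\to\infty}\frac{H_b(r_jy)}{r_j}\ge\frac{2|b|}n\,y\cdot e=\frac{|b|}n|y|^2.
\]
Since $\fint_{\partial B_1(e)}|y|^{2-n}=1$, a further use of Fatou's lemma yields
\begin{equation}\label{eq:Kbeta}
K\ge\frac{2|b|}{n\beta}.
\end{equation}

\step{Step 4: Two upper bounds for $\beta$.}
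By \eqref{eq:poisson} and Fatou's lemma, there is $y\in\partial B_1(e)\setminus\{0\}$ such that $H_b(r_jy)\to0$ along a subsequence. Since $H_{tb}\ge0$ for all $t\in\R$, we have $(b\cdot\nabla\tau)^2\le|b|^2hJ$. Equivalently,
\[
(h-b\cdot\nabla\tau)^2\le hH_b.
\]
Evaluating at $r_jy$ and using $0\le h\le a$, we obtain $\beta|b|\le a$. Together with \eqref{eq:Kbeta}, this is the first bound in \eqref{eq:key}.

Next, let $z_j(x):=(1-U_D(r_jx))/r_j\ge0$. These functions are locally uniformly bounded, by \eqref{eq:twopoint} with $y=r_je$. By \eqref{eq:balls}, they eventually vanish on compact subsets of $\{x\cdot e>0\}$, and are eventually harmonic on compact subsets of $\{x\cdot e<0\}$. So a subsequence converges in $L^1_\loc(\R^n)$ to a function $z$.

Apply \eqref{eq:twopoint} to pairs of points symmetric across $e^\perp$. By \eqref{eq:blowup} we find $z\le\frac{n-2}{n\beta}(x\cdot e)_-$. Hence $z=\beta'(x\cdot e)_-$ with $0\le\beta'\le\frac{n-2}{n\beta}$. The measures $\Delta z_j\ge0$ converge weakly to $\Delta z$, so
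\[
r_j^{1-n}\nu_a(B_{r_j})\to\beta'\omega_{n-1},
\]
where $\omega_{n-1}$ is the volume of the unit ball of $\R^{n-1}$. The set $\{m=a\}$ separates the two balls in \eqref{eq:balls}. Projecting it onto $e^\perp$ gives $\sigma_a(B_r)\ge(\omega_{n-1}-o(1))r^{n-1}$. Therefore
\[
\rho_a(0)\le\beta'\le\frac{n-2}{n\beta}.
\]
Together with \eqref{eq:Kbeta}, this is the second bound in \eqref{eq:key}.
\end{proof}

\section{Capacitary estimates on \texorpdfstring{$f(u)$}{f(u)}}

Until Section~\ref{sec:conclusion} we assume that $f\in\NN\cap C^\infty(\R)$, and that $u\in C^\infty(B_{12})$ is a stable solution with $\|u\|_{L^1(B_{12})}\le1$. All constants are now dimensional. Testing the equation with a cutoff gives $\int_{B_{11}}f(u)\le C$.

For $R\in\{3,8\}$, fix $\psi_R\in C_c^\infty(B_{R+3})$ with $0\le\psi_R\le1$ and $\psi_R=1$ in $B_{R+2}$. Set
\[
g_R:=\psi_Rf(u),\qquad m_R:=\MM g_R.
\]
Then $\|g_R\|_{L^1}\le C$ and $m_3\le m_8$. The function $m_8$ serves only to control the cutoff errors for $m_3$.

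\subsection{A general a priori inequality}

The convexity of $f$ enters in the first step of the next proof.

\begin{lemma}\label{lem:stab}
There is $C_0=C_0(n)\ge1$ with the following property. Let $g=g_R$, $m=m_R$, and $\Lambda:=m+C_0$. Then, for all $\zeta\in C^1_c(B_R)$,
\begin{equation}\label{eq:stab}
\max\bigg\{\frac2n\int|\nabla\Lambda|^2\zeta^2,\ \frac2{n-2}\int_0^\infty(a+C_0)\int\zeta^2\,d\nu_a\,da\bigg\}
\le\int\Lambda^2|\nabla\zeta|^2+C_0\int\Lambda\zeta^2.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: Verification of \eqref{eq:hypA}.}
Let $D=D_a$, $\tau=\tau_D$, and $x_0\in B_R\cap\partial D$. Set $V:=f'(u(x_0))$, and let $\ell\le f$ be the tangent line to $f$ at $u(x_0)$. There is a point of $B_1$ at which $|u|+f(u)\le C$. Since $\ell$ has slope $V\ge0$, it follows that $\ell(t)\le C(1+V)(1+|t|)$ for all $t$.

Consider
\[
k:=\big(g+G_D(\Delta g)\big)-\ell(u)+V\,G_Dg.
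\]
The first term is the harmonic function in $D$ with boundary values $g$, so it is nonnegative. By the equation, $k$ is harmonic in $D\cap B_{R+2}$. Its boundary values on $\partial D\cap B_{R+2}$ are $f(u)-\ell(u)\ge0$. Moreover,
\[
k\ge-\ell(u)\ge-C(1+V)(1+|u|).
\]
Choose $R'\in(R+\frac32,R+2)$ with $\int_{\partial B_{R'}}|u|\le C$. Comparing $k$ in $D\cap B_{R'}$ with a multiple of the Poisson integral of $1+|u|$, we get $k\ge-C(1+V)$ in $D\cap\overline{B_{R+1}}$.

The function $|x-x_0|^2+2n\tau$ is nonnegative and harmonic in $D$. A second comparison gives
\[
k\ge-C(1+V)\big(|x-x_0|^2+2n\tau\big)\qquad\text{in }D\cap B_1(x_0).
\]
Finally, $G_Dg=w_a+a\tau$, and both $w_a$ and $g-\ell(u)$ are $o(|x-x_0|)$. Hence \eqref{eq:hypA} holds with $A=V(a+C_0)+C_0$, for a dimensional $C_0\ge1$.

\step{Step 2: Stability.}
Define $K:=\Delta m+f'(u)\Lambda+C_0$ a.e.\ in $B_R$. Since $m$ is semiconvex, its distributional Laplacian is at least $\Delta m\,dx$. Stability with $\xi=\Lambda\zeta$ therefore gives
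\[
0\le\int\Big(\Lambda^2|\nabla\zeta|^2+\nabla\Lambda\cdot\nabla(\Lambda\zeta^2)-f'(u)\Lambda^2\zeta^2\Big)
\le\int\Lambda^2|\nabla\zeta|^2-\int(K-C_0)\Lambda\zeta^2.
\]
On $\{\nabla m=0\}$ we have $\Delta m=0$ a.e., so $K\ge0$ a.e.\ there. By the coarea formula,
\[
\int K\Lambda\zeta^2\ge\int_0^\infty(a+C_0)\int\frac{K}{|\nabla m|}\,\zeta^2\,d\sigma_a\,da.
\]
Inserting either of the two bounds in \eqref{eq:key} proves \eqref{eq:stab}.
\end{proof}

\subsection{Two auxiliary bounds}

From now on, $m$, $\Lambda$, $D_a$, and $\nu_a$ refer to $g_3$.

\begin{lemma}\label{lem:energy}
There is $a_0=a_0(n)\ge C_0$ such that $D_{a_0}\subset B_7$ and
\[
\int_{B_3}\Lambda^2+\int_{a_0}^\infty a\,\capa(D_a)\,da\le C.
\]
\end{lemma}

\begin{proof}
The inclusion follows from Lemma~\ref{lem:basic}(c). Take $\eta\in C_c^\infty(B_8)$ with $0\le\eta\le1$ and $\eta=1$ in $B_7$. Set
\[
\tilde\Lambda:=m_8+C_0,\qquad k:=\tfrac{3n}2+1,\qquad z:=\eta^k\tilde\Lambda.
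\]
The first bound in \eqref{eq:stab}, with $R=8$ and $\zeta=\eta^k$, and H\"older's inequality give
\[
\|\nabla z\|_{L^2}\le C\|\eta^{k-1}\tilde\Lambda\|_{L^2}
\le C\|z\|_{L^{2n/(n-2)}}^{1-1/k}\Big(\int_{B_8}\tilde\Lambda^{1/2}\Big)^{2/k}.
\]
The last integral is at most $C$, by the weak $L^1$ bound in Lemma~\ref{lem:basic}(c). Sobolev's inequality then yields $\|z\|_{H^1}\le C$. Since $\Lambda\le z$ in $B_7$, this controls $\int_{B_3}\Lambda^2$.

For $a\ge a_0$ we have $D_a\subset\{z>a\}$. Truncating $z$ as in \cite{Maz} gives
\[
\capa(D_a)\le\frac4{a^2}\int_{\{a/2<z<a\}}|\nabla z|^2.
\]
It remains to multiply by $a$ and integrate.
\end{proof}

We now fix
\begin{equation}\label{eq:theta}
\theta:=\frac1{1+\sqrt{n-1}},\qquad\text{so that}\qquad1-2\theta=(n-2)\theta^2=\frac2{p_n}.
\end{equation}

\begin{lemma}\label{lem:picone}
Let $\mu\in C_c^\infty(\R^n)$ be a probability density, $W:=\Gamma*\mu$, and $\phi:=W^\theta$. For every bounded open set $D$,
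\[
\int\phi^2\,d\nu_D\ge(n-2)\int_D|\nabla\phi|^2+\int_DW^{-2/p_n}\mu.
\]
\end{lemma}

\begin{proof}
This is a Picone-type computation. Write $U=U_D$. The ratio $v:=W/U$ lies between two positive constants, so $Wv^{2\theta-1}$ and $Uv^{2\theta-1}$ belong to $\dot H^1(\R^n)$. Test $-\Delta U=\nu_D$ with the first function and $-\Delta W=\mu$ with the second. Subtracting,
\begin{align*}
\int W^{2\theta}U^{1-2\theta}\,d\nu_D-\int W^{2\theta-1}U^{2-2\theta}\mu
&=\int(W\nabla U-U\nabla W)\cdot\nabla v^{2\theta-1}\\
&=(1-2\theta)\int U^2v^{2\theta-2}|\nabla v|^2.
\end{align*}
We conclude by \eqref{eq:theta}, since $U\le1$ everywhere and $U=1$ in $D$.
\end{proof}

\subsection{The main a priori estimate}

\begin{proposition}\label{prop:main}
For every probability density $\mu\in C_c^\infty(B_1)$,
\[
\int f(u)^2\,(\Gamma*\mu)^{-2/p_n}\,\mu\le C(n).
\]
\end{proposition}

\begin{proof}
Let $W$ and $\phi$ be as in Lemma~\ref{lem:picone}. Take $\eta\in C_c^\infty(B_3)$ with $0\le\eta\le1$ and $\eta=1$ in $B_2$. We use the second bound in \eqref{eq:stab} with $\zeta=\eta\phi$. Both sides will contain the quantity
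\[
X:=\int_{a_0}^\infty2(a+C_0)\int_{D_a}|\nabla\phi|^2\,dx\,da.
\]
It is finite, because $m$ is bounded and $\phi$ is smooth.

\step{Step 1: Upper bound for the right-hand side.}
Outside $B_2$ we have $\phi+|\nabla\phi|\le C$. Lemma~\ref{lem:picone} with $D=B_2$ then gives $\int_{B_2}|\nabla\phi|^2\le C$. Since
\[
\Lambda^2\le(a_0+C_0)^2+\int_{a_0}^\infty2(a+C_0)\chi_{D_a}\,da,
\]
Lemma~\ref{lem:energy} yields $\int\Lambda^2|\nabla\zeta|^2\le X+C$.

Next, $4\theta(n-2)=4(\sqrt{n-1}-1)<n$, so $\int_{B_3}W^{4\theta}\le C$. By Cauchy--Schwarz, $\int\Lambda\zeta^2\le C$. The right-hand side of \eqref{eq:stab} is thus at most $X+C$.

\step{Step 2: Lower bound for the left-hand side.}
Since $\phi\le C$ outside $B_2$, we have $\int\zeta^2\,d\nu_a\ge\int\phi^2\,d\nu_a-C\capa(D_a)$. By Lemmas~\ref{lem:energy} and~\ref{lem:picone}, the left-hand side of \eqref{eq:stab} is at least
\[
X+\frac2{n-2}\int_{a_0}^\infty a\int_{D_a}W^{-2/p_n}\mu\,dx\,da-C.
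\]

\step{Step 3: Conclusion.}
Cancelling $X$, we obtain $\int(m^2-a_0^2)_+W^{-2/p_n}\mu\le C$. In $B_1$ we have $W\ge c$ and $m\ge f(u)$, and the result follows.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:cap} and Corollary~\ref{cor:int}}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
First let $u$ be as above, and let $E\Subset\{f(u)>a\}\cap B_1$ be open and nonempty. Choose as $\mu$ a mollification of $\nu_E/\capa(E)$ supported in $\{f(u)>a\}\cap B_1$. Then $\Gamma*\mu\le1/\capa(E)$, and Proposition~\ref{prop:main} gives $a^2\capa(E)^{2/p_n}\le C$. Capacity is continuous along increasing unions. By homogeneity, we deduce
\begin{equation}\label{eq:capsmooth}
\capa\big(\{f(u)>a\}\cap B_1\big)\le Ca^{-p_n}\|u\|_{L^1(B_{12})}^{p_n}.
\end{equation}

If $(u,f)\in\sol(B_{13})$, take the smooth pairs $(u_j,f_j)$ of Lemma~\ref{lem:approx}. The sets $\{f_j(u_j)>a\}$ increase to $\{f(u)>a\}$, so \eqref{eq:capsmooth} passes to the limit. Scaling and covering give \eqref{eq:cap}. Optimality was shown in Example~\ref{ex:radial}.
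\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
By covering, \eqref{eq:cap} also holds in $B_{3/4}$. Sobolev's inequality gives $|E|\le C\capa(E)^{n/(n-2)}$, so $\|f(u)\|_{L^{q,\infty}(B_{3/4})}\le C\|u\|_{L^1(B_1)}$. The first assertion follows from the Calder\'on--Zygmund estimate in $L^{q,\infty}$.

For open $E\subset B_{1/2}$, testing stability with $U_E$ times a fixed cutoff gives $\int_Ef'(u)\le C\capa(E)$. The second assertion follows from \eqref{eq:cap} and the layer cake formula.
\end{proof}

\section{The size of the singular set}

\subsection{Points where the averages of \texorpdfstring{$f(u)$}{f(u)} grow fast}

For $(u,f)\in\sol(\Omega)$ and $\gamma>0$, define the Borel set
\[
E_\gamma:=\Big\{x\in\Omega:\ \limsup_{r\downarrow0}\,r^\gamma\fint_{B_r(x)}f(u)=+\infty\Big\}.
\]

\begin{proposition}\label{prop:growth}
If $\gamma\ge\gamma_n$, then $E_\gamma=\emptyset$. Otherwise $\dim_\HH E_\gamma\le n-2-p_n\gamma$.
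\end{proposition}

\begin{proof}
We may assume that $\Omega=B_1$ and $\|u\|_{L^1(B_1)}\le1$, and consider only $E_\gamma\cap B_{1/4}$. Let $0\le s<n-2$. Let $\mu$ be a probability measure on $B_{1/4}$ with $\mu(B_r(x))\le Cr^s$ for all balls. For $r<1/4$ set $\mu_r:=\mu*\chi_{B_r}/|B_r|$. Then
\[
\Gamma*\mu_r(x)\le C\int(r+|x-y|)^{2-n}\,d\mu(y)\le Cr^{s+2-n}.
\]
For every bounded open set $E$, it follows that
\[
\mu_r(E)\le\int U_E\,d\mu_r=\int\Gamma*\mu_r\,d\nu_E\le Cr^{s+2-n}\capa(E).
\]
Theorem~\ref{thm:cap} therefore gives
\begin{equation}\label{eq:avg}
\int\fint_{B_r(x)}f(u)\,d\mu(x)=\int f(u)\,d\mu_r
\le\int_0^\infty\min\{1,Cr^{s+2-n}a^{-p_n}\}\,da\le Cr^{-\frac{n-2-s}{p_n}}.
\end{equation}
Taking $s=0$ and $\mu$ a Dirac mass proves the first assertion.

Now let $\gamma<\gamma_n$. Suppose that $\HH^s(E_\gamma\cap B_{1/4})>0$ for some $s\in(n-2-p_n\gamma,n-2)$. Frostman's lemma provides a measure $\mu$ as above, concentrated on $E_\gamma$. By \eqref{eq:avg},
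\[
\sum_{k\ge3}2^{-k\gamma}\fint_{B_{2^{-k}}(x)}f(u)<+\infty\qquad\text{for $\mu$-a.e.\ }x.
\]
This is incompatible with $x\in E_\gamma$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:dim} and~\ref{thm:Qf}}

We first record what happens at a point $x_0\in\Sigma(u)\setminus E_\gamma$. Write
\[
\avg_r:=\fint_{B_r(x_0)}u,\qquad\osc_r:=\fint_{B_r(x_0)}|u-\avg_r|.
\]
For small $r$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
f(\avg_r)\le\fint_{B_r(x_0)}f(u)\le C_1r^{-\gamma}.
\end{equation}
We integrate the identity $\frac d{dr}\fint_{\partial B_r(x_0)}u=-\frac rn\fint_{B_r(x_0)}f(u)$. Since $u(x_0)=T_f$ and $u$ is locally bounded below, we obtain
\begin{align}
T_f<+\infty\ \text{ and }\ T_f-\avg_r&\le Cr^{2-\gamma}&&\text{if }\gamma<2,\label{eq:small}\\
\osc_r&\le Cr^{2-\gamma}&&\text{if }\gamma>2.\label{eq:large}
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
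In case (i), \eqref{eq:small} shows that $\Sigma(u)\subset E_\gamma$ for every $\gamma<2$.

In case (ii), let $\gamma<1$. If some point belonged to $\Sigma(u)\setminus E_\gamma$, then \eqref{eq:jensen} and \eqref{eq:small} would give $f(T_f-\delta)\le C\delta^{-\gamma/(2-\gamma)}$ for small $\delta$. Then $f$ would be integrable near $T_f$. So $\Sigma(u)\subset E_\gamma$ for every $\gamma<1$.

In both cases we conclude by Proposition~\ref{prop:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Qf}]
We use \cite[Corollary 3.3]{FF}: there is $M=M(n)$ such that $x_0\notin\Sigma(u)$ whenever $r^2f'(\avg_r+M\osc_r)<1$ for some ball $B_r(x_0)\Subset\Omega$.

Let $\alpha:=\limsup_{t\uparrow T_f}\log f(t)/\log f'(t)$. By Theorem~\ref{thm:cap}, the set $\Sigma(u)\subset\{f(u)=+\infty\}$ has zero capacity. This settles the case $\alpha=0$. Otherwise, by Proposition~\ref{prop:growth}, it suffices to show that $\Sigma(u)\subset E_\gamma$ for $0<\gamma<2\alpha$ with $\gamma\ne2$.

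Suppose that $x_0\in\Sigma(u)\setminus E_\gamma$. For $t<T_f$ close to $T_f$, define $r$ by $f(t)=2C_1r^{-\gamma}$. By \eqref{eq:jensen} and convexity, $\avg_r<t$ and
\[
f'(t)\ge\frac{C_1r^{-\gamma}}{t-\avg_r}.
\]
We claim that $f'(t)\ge cr^{-2}$. If $\gamma<2$, this follows from \eqref{eq:small}. If $\gamma>2$ and $t\le\avg_r+M\osc_r$, it follows from \eqref{eq:large}. In the remaining case it follows from the quoted criterion and the monotonicity of $f'$.

Hence $f'(t)\ge cf(t)^{2/\gamma}$ for all $t$ near $T_f$. This gives $\alpha\le\gamma/2$, a contradiction.
\end{proof}

\appendix
\section{Approximation by smooth solutions}

The following is a variant of \cite[Proposition 4.2]{CFRS} with smooth nonlinearities.

\begin{lemma}\label{lem:approx}
Let $(u,f)\in\sol(B_{13})$. There are $f_j\in\NN\cap C^\infty(\R)$ and stable solutions $u_j\in C^\infty(B_{12})$ of $-\Delta u_j=f_j(u_j)$ such that $u_j\to u$ in $L^1(B_{12})$ and $f_j(u_j)\uparrow f(u)$ at every point of $B_{12}$.
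\end{lemma}

\begin{proof}
Let $\varrho\in C_c^\infty((0,1))$ be a probability density, and set
\[
\hat f_j(t):=\inf_s\{f(s)+j|t-s|\},\qquad f_j(t):=\int_0^1\hat f_j(t-s/j)\varrho(s)\,ds.
\]
The functions $f_j\in\NN$ are smooth and Lipschitz, increase with $j$, and satisfy $f_j\le f$ and $f_j'\le f'$. Since $f$ is left-continuous, $f_j(t_j)\uparrow f(t)$ whenever $t_j\uparrow t$.

Let $u_0\le u$ be the harmonic replacement of $u$ in $B_{12}$. The function $u$ is a supersolution for $f_j$. Monotone iteration from $u_0$ therefore produces solutions $u_j\in u+H^1_0(B_{12})$ with $u_0\le u_j\le u_{j+1}\le u$. They are bounded in $H^1$, as are the iterates, because
\[
\int|\nabla(u_j-u_0)|^2\le\int f(u)(u-u_0)=\int|\nabla(u-u_0)|^2.
\]
They are smooth by elliptic regularity, and stable because $f_j'(u_j)\le f'(u)$.

The function $z:=u-\lim_ju_j\in H^1_0(B_{12})$ is nonnegative and satisfies
\[
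-\Delta z=f(u)-f(u-z)\le f'(u)z.
\]
Hence $\int|\nabla z|^2-f'(u)z^2\le0$. By stability, the extension of $z$ by zero minimizes this quadratic form in $H^1_0(B_{25/2})$. It therefore solves $-\Delta z=f'(u)z\ge0$ in that ball. Since it vanishes on an open set, $z\equiv0$.

The superharmonic functions $u$ and $\lim_ju_j$ agree almost everywhere, hence everywhere. The conclusion follows.
\end{proof}

\end{document}
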